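\documentclass[10pt,a4paper,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\spr}{spr}
\DeclareMathOperator{\dist}{dist}
\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\KK}{\mathbb K}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cM}{\mathcal M}
\newcommand{\cV}{\mathcal V}
\newcommand{\cX}{\mathcal X}
\newcommand{\eps}{\varepsilon}

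\begin{document}
\title[Dominated splittings and smooth perturbations]{Dominated splittings and periodic data under smooth perturbations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove versions of the Liao--Ma\~n\'e dichotomy for linear cocycles over hyperbolic systems in which the perturbations are small in a smooth or H\"older topology. There is no bunching assumption and no restriction on the dimension. If a H\"older cocycle with values in $\GL(d,\CC)$ has no dominated splitting of index $k$, then either its $k$-th and $(k+1)$-th Lyapunov exponents coincide for some ergodic measure, or a $C^\infty$-small perturbation makes them coincide on a periodic orbit. As a consequence, a complex cocycle whose periodic data remain hyperbolic under $C^\infty$-small perturbations is uniformly hyperbolic, and for a $C^r$-generic complex cocycle, $0<r\le\infty$, domination is equivalent to a uniform gap in the periodic data. For real cocycles over subshifts of finite type and Anosov diffeomorphisms we obtain these two consequences in H\"older topologies.
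\end{abstract}

\maketitle

\section{Introduction}

Dominated splittings entered dynamics as a way of passing from information on periodic orbits to uniform estimates. In their work on the Stability Conjecture, Liao \cite{Liao} and Ma\~n\'e \cite{Mane} showed that if a family of periodic products of matrices stays hyperbolic when the factors are perturbed, then its stable and unstable spaces form a dominated splitting. This argument and its descendants, such as \cite{BGV}, modify each factor independently of the others. They therefore belong to the $C^0$ topology for cocycles and, through Franks' lemma \cite{Franks}, to the $C^1$ topology for diffeomorphisms. In a finer topology such independence is lost, because a long periodic orbit returns very close to itself. The aim of this paper is to recover the conclusion in H\"older and smooth topologies.

Let $f\colon M\to M$ be a hyperbolic system and let $A$ be a H\"older cocycle over $f$. If $A$ has a dominated splitting of index $k$, then the Lyapunov exponents $\lambda_k$ and $\lambda_{k+1}$ are uniformly separated over all invariant measures. The converse, which is the subject of \cite[Question 2.6]{KP}, is false in general, as shown by Gogolev \cite{Gog} and Velozo \cite{Vel}. In Theorem \ref{thm: complex} we prove that every complex counterexample is unstable in a very strong sense: a $C^\infty$-small perturbation of it has a periodic orbit with $\lambda_k=\lambda_{k+1}$. For real cocycles, Theorem \ref{thm: equi} characterizes domination through the response of the periodic data to $C^\infty$-small perturbations, and Theorem \ref{thm: holder} shows that a H\"older-small perturbation turns the singular values along any long orbit segment into approximate periodic data. We deduce in Theorem \ref{thm: star} that persistent hyperbolicity of the periodic data implies uniform hyperbolicity.

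Earlier criteria for domination in terms of periodic data restrict either the data or the cocycle. DeWitt and Gogolev \cite{DG} treated data that are constant or nearly so, and Backes \cite{B25}, whose paper was our starting point, extended their theorem to quasi-compact operator cocycles. A uniform gap is known to suffice for locally constant cocycles (Kassel and Potrie \cite{KP}), for fiber-bunched cocycles that are two-dimensional (Velozo \cite{Vel}) or typical (Park \cite{Park}), and for strongly bunched cocycles (Backes \cite{B26}). Yemini \cite{Yem} obtained domination from a uniform gap that persists under $C^0$ perturbations. In $\SL(2,\R)$ one can create elliptic periodic products by composing with rotations, see \cite{ABY}, but this relies on the cyclic order of the projective line. Our results need neither bunching nor narrowness, and Corollary \ref{cor: generic} answers the question of Kassel and Potrie positively for generic cocycles over hyperbolic systems. Related questions on typical regular cocycles are discussed in \cite{Bochi}. Unlike \cite{B25}, we work in finite dimension.

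The proof of Theorem \ref{thm: complex} has three steps. First, by a shadowing argument in the spirit of \cite{DG}, lack of domination produces periodic measures that converge to a measure $\nu$ and along which $\lambda_1+\dots+\lambda_k$ falls short of its value at $\nu$ by a definite amount. Second, and this is the main point, we show that a $C^\infty$-small perturbation restores almost all of the missing growth. The perturbation lives at a spatial scale $e^{-CN}$, so its amplitude must be exponentially small in $N$. However, we place it where the orbit passes with frequency much less than $1/N$. It then enters the periodic product through a polynomial of low degree, and a variant of Herman's subharmonicity trick \cite{Her} shows that its small amplitude costs almost nothing. Third, if the two exponents never collide then $\lambda_1+\dots+\lambda_k$ is harmonic in the parameter, and the first two steps contradict Harnack's inequality. Links between harmonicity of exponents and stability or domination appear in other settings in \cite{MB} and \cite{AJS}.

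The results are stated in Section \ref{sec: statements}. Section \ref{sec: prelim} collects the tools, Section \ref{sec: proofs} contains the proofs, and Section \ref{sec: applications} derives the consequences for generic cocycles.

\section{Statements}\label{sec: statements}

\subsection{Hyperbolic systems}
Throughout, $M$ is infinite and $f\colon M\to M$ is of one of two types:
\begin{itemize}
\item[(S)] a transitive two-sided subshift of finite type, with $\dist(x,y)=e^{-\min\{|j|:\,x[j]\ne y[j]\}}$, where $x[j]$ is the $j$-th symbol of $x$;
\item[(H)] the restriction of a $C^\infty$ diffeomorphism of a closed Riemannian manifold to a transitive locally maximal hyperbolic set.
\end{itemize}
We say that $f$ is \emph{Anosov} if it is of type (H) and $M$ is the whole manifold. We write $x_i=f^i(x)$, and we fix $\kappa>0$ such that $f$ and $f^{-1}$ are $e^\kappa$-Lipschitz.

Transitivity and shadowing (see \cite[Ch.~18]{KH}) give the following \emph{closing property}. There are $c_0,\theta,l>0$ such that for all $x\in M$ and all integers $n,s\ge1$ there is $p\in\Fix(f^m)$ with
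\begin{equation}\label{eq: closing}
n+2s\le m\le n+2s+l\quad\text{and}\quad \dist(p_i,x_i)\le c_0e^{-\theta s}\ \text{ for }0\le i\le n.
\end{equation}

\subsection{Cocycles and their perturbations}
Let $\KK$ be $\R$ or $\CC$. A \emph{cocycle} is a continuous map $A\colon M\to\GL(d,\KK)$, and its iterates are $A^n(x)=A(x_{n-1})\cdots A(x_0)$.

In case (S), a map is called \emph{smooth} if it is locally constant, and $\|\cdot\|_r$ is the $r$-H\"older norm, which is meaningful for all $r>0$. In case (H), smooth means $C^\infty$ on the ambient manifold, $\|\cdot\|_r$ is the usual $C^r$ norm, and H\"older exponents are at most $1$. In both cases $\|\cdot\|_r$ dominates the supremum norm. For a map $W$ with values in the $d\times d$ matrices and $\|W\|_r<1$, we put
\[
A_W(x)=A(x)\,(I+W(x)).
\]
In this way it makes sense to perturb a cocycle that is only H\"older by a $C^\infty$-small amount.

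\subsection{Dominated splittings}
Let $1\le k<d$. A \emph{dominated splitting of index $k$} is a continuous $A$-invariant splitting $\KK^d=\cE(x)\oplus\cF(x)$ with $\dim\cE(x)=k$ for which there are $C>0$ and $\tau\in(0,1)$ such that
\[
\|A^n(x)v\|\le C\tau^n\|A^n(x)u\|
\]
for all $x\in M$, $n\ge1$ and unit vectors $u\in\cE(x)$, $v\in\cF(x)$. The cocycle is \emph{uniformly hyperbolic} if it has a continuous invariant splitting, possibly trivial, into a uniformly expanded and a uniformly contracted subbundle. Both properties are $C^0$-open, and the subbundles depend continuously on the cocycle.

\subsection{Lyapunov exponents and periodic data}
Let $\cM(f)$ be the set of invariant probability measures with the weak$^*$ topology. For $\mu\in\cM(f)$ put $L_0=0$ and
\[
L_q(A,\mu)=\inf_{n\ge1}\frac1n\int\log\|\Lambda^qA^n\|\,d\mu,\qquad \lambda_q(A,\mu)=L_q(A,\mu)-L_{q-1}(A,\mu).
\]
For ergodic $\mu$ the numbers $\lambda_1\ge\dots\ge\lambda_d$ are the Lyapunov exponents. In general they are the averages of the exponents over the ergodic decomposition.

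If $p\in\Fix(f^n)$, we denote by $\mu_p$ the invariant measure on its orbit, and we write $p$ in place of $\mu_p$ in the notation above. The numbers $e^{n\lambda_q(A,p)}$ are the moduli of the eigenvalues of $A^n(p)$, and $e^{nL_q(A,p)}$ is the spectral radius $\spr(\Lambda^qA^n(p))$.

\begin{definition}
The cocycle $A$ has a \emph{$k$-gap} if $\lambda_k(A,\mu)>\lambda_{k+1}(A,\mu)$ for every ergodic $\mu$. It has a \emph{uniform periodic $k$-gap} if
\[
\inf_{p\in\Per(f)}\big(\lambda_k(A,p)-\lambda_{k+1}(A,p)\big)>0.
\]
\end{definition}

Domination implies both conditions. For H\"older cocycles the second condition implies the first, by Theorem \ref{thm: kalinin} below.

\subsection{Main results in the smooth topology}

\begin{theorem}\label{thm: complex}
Let $A\colon M\to\GL(d,\CC)$ be a H\"older cocycle that has a $k$-gap and no dominated splitting of index $k$. Then for all $r,\eps>0$ there are a smooth complex $W$ with $\|W\|_r<\eps$ and a periodic point $p$ such that
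\[
\lambda_k(A_W,p)=\lambda_{k+1}(A_W,p).
\]
\end{theorem}

In particular, among complex $C^r$ cocycles, $0<r\le\infty$, the interior of the set of cocycles with a $k$-gap is exactly the set of cocycles with a dominated splitting of index $k$. No uniformity of the gap is involved. The next criterion uses only real perturbations.

\begin{theorem}\label{thm: equi}
A H\"older cocycle $A\colon M\to\GL(d,\KK)$ has a dominated splitting of index $k$ if and only if it has a $k$-gap and the functions $L_k(\cdot,p)$ are equicontinuous at $A$ in the $C^\infty$ topology. The latter means that for every $\gamma>0$ there are $r,\eps>0$ such that
\[
|L_k(A_W,p)-L_k(A,p)|<\gamma
\]
for all $p\in\Per(f)$ and all smooth real $W$ with $\|W\|_r<\eps$.
\end{theorem}

\subsection{Main result in the H\"older topology}
Let $\sigma_1\ge\dots\ge\sigma_d$ denote singular values.

\begin{theorem}\label{thm: holder}
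Suppose that $f$ is of type \textup{(S)} or Anosov, that $A\colon M\to\GL(d,\KK)$ is $\beta$-H\"older, and that $0<\alpha<\beta$. For every $\eps>0$ there is $n_0$ such that the following holds. For all $x\in M$ and $n\ge n_0$ there are a smooth $W$ with entries in $\KK$ and $\|W\|_\alpha<\eps$, and a periodic point $p$, such that
\[
\Big|\lambda_q(A_W,p)-\frac1n\log\sigma_q(A^n(x))\Big|<\eps\quad\text{for }1\le q\le d.
\]
In particular, if $A$ has no dominated splitting of index $k$, then $\|W\|_\alpha$ and $\lambda_k(A_W,p)-\lambda_{k+1}(A_W,p)$ can be made simultaneously as small as we wish.
\end{theorem}

\subsection{Star cocycles}
We borrow the terminology used for diffeomorphisms and flows.

\begin{definition}
A cocycle $A\colon M\to\GL(d,\KK)$ is \emph{$C^r$-star} if there is $\eps>0$ such that $A_W^n(p)$ has no eigenvalue of modulus one whenever $p\in\Fix(f^n)$ and $W$ is smooth, has entries in $\KK$ and satisfies $\|W\|_r<\eps$.
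\end{definition}

The condition becomes weaker as $r$ grows.

\begin{theorem}\label{thm: star}
Let $A\colon M\to\GL(d,\KK)$ be $\beta$-H\"older and let $r>0$. Assume that
\begin{enumerate}
\item $\KK=\CC$, or
\item $\KK=\R$, $r<\beta$, and $f$ is of type \textup{(S)} or Anosov.
\end{enumerate}
Then $A$ is $C^r$-star if and only if it is uniformly hyperbolic.
\end{theorem}

\begin{remark}
Two questions remain open. We do not know whether case (2) holds for $r\ge\beta$, and in particular for real cocycles over a manifold with $r\ge1$. We also do not know whether the $k$-gap hypothesis can be dropped from Theorem \ref{thm: complex}, that is, whether a coincidence of exponents for an ergodic measure can always be transferred exactly to a periodic orbit.
\end{remark}

\section{Preliminaries}\label{sec: prelim}
From now on $A$ is a $\beta$-H\"older cocycle, and $b\ge1$ satisfies $\|\Lambda^qA(x)^{\pm1}\|\le e^b$ for all $q$ and $x$. The letter $C$ stands for positive constants whose value may change from line to line.

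\subsection{Two known theorems}
The first is due to Bochi and Gourmelon and the second to Kalinin.

\begin{theorem}[{\cite[Theorem A]{BG}}]\label{thm: BG}
The cocycle $A$ has a dominated splitting of index $k$ if and only if there are $C>0$ and $\tau\in(0,1)$ such that $\sigma_{k+1}(A^n(x))\le C\tau^n\sigma_k(A^n(x))$ for all $x\in M$ and $n\ge1$.
\end{theorem}

\begin{theorem}[{\cite[Theorem 1.4]{Kal}}]\label{thm: kalinin}
For every ergodic $\mu$ and every $\eps>0$ there is $p\in\Per(f)$ with $|\lambda_q(A,p)-\lambda_q(A,\mu)|<\eps$ for all $q$.
\end{theorem}

The complex versions follow by identifying $\CC^d$ with $\R^{2d}$. This doubles all multiplicities, and a real dominated splitting of index $2k$, being unique, is preserved by multiplication by $i$.

Taking $C=j$ and $\tau=e^{-1/j}$ in Theorem \ref{thm: BG}, we see that if $A$ has no dominated splitting of index $k$, then there are points $x^j$ and integers $n_j\to\infty$ with
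\begin{equation}\label{eq: nondom}
\frac1{n_j}\log\frac{\sigma_k(A^{n_j}(x^j))}{\sigma_{k+1}(A^{n_j}(x^j))}\longrightarrow0.
\end{equation}

\subsection{Volume growth along orbit segments}

\begin{lemma}\label{lem: nearby}
There is $K>0$ such that $\dist(x,y)\le e^{-Kn}$ implies
\[
|\log\sigma_q(A^n(x))-\log\sigma_q(A^n(y))|\le1\quad\text{for all }q.
\]
\end{lemma}

\begin{proof}
Telescoping gives $\|A^n(x)-A^n(y)\|\le Cne^{bn}(e^{\kappa n}\dist(x,y))^\beta$. Hence $\|A^n(x)^{-1}A^n(y)-I\|\le1/2$ if $K$ is large.
\end{proof}

In the rest of this subsection we fix $q$ and write $a_n(x)=\log\|\Lambda^qA^n(x)\|$. Given $n,N\ge1$ and $0\le j<N$, let $m_j$ be the number of integers in $[0,n)$ congruent to $j$ modulo $N$. Since $j+m_jN\in[n,n+N)$, we have
\begin{equation}\label{eq: blocks}
|a_n(x)-a_{m_jN}(x_j)|\le2bN.
\end{equation}

\begin{lemma}\label{lem: usc}
The function $(B,\mu)\mapsto L_q(B,\mu)$ is upper semicontinuous for the $C^0$ and weak$^*$ topologies. Moreover, if $n_j\to\infty$ and $\frac1{n_j}\sum_{i<n_j}\delta_{f^i(x^j)}\to\nu$, then
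\[
\limsup_{j\to\infty}\frac1{n_j}a_{n_j}(x^j)\le L_q(A,\nu).
\]
\end{lemma}

\begin{proof}
The function $L_q$ is an infimum of continuous functions. Applying subadditivity in \eqref{eq: blocks} and averaging over the residue classes, we get
\[
a_n(x)\le\frac1N\sum_{i<n}a_N(x_i)+2bN.
\]
So the upper limit is at most $\frac1N\int a_N\,d\nu$ for every $N$.
\end{proof}

The next lemma is a simple form of the avalanche principle of Goldstein and Schlag \cite{GS}.

\begin{lemma}\label{lem: avalanche}
Let $1\le q<d$ and $0<\omega\le1$. Suppose that every point $y=x_i$ with $0\le i<n$ satisfies
\[
a_{2N}(y)\ge a_N(y)+a_N(y_N)+\log\omega\quad\text{and}\quad\frac{\sigma_{q+1}(A^N(y))}{\sigma_q(A^N(y))}\le\frac{\omega^2}{100}.
\]
Then
\[
a_n(x)\ge\frac1N\sum_{i<n}a_N(x_i)+\frac nN\log\frac\omega2-2bN.
\]
\end{lemma}

\begin{proof}
Fix $0\le j<N$. For $0\le t<m_j$ let $g_t$ be $\Lambda^qA^N(x_{j+tN})$ divided by its norm. The singular value decomposition gives $g_t=u_tv_t^*+R_t$, with unit vectors $u_t,v_t$, with $u_t^*R_t=0$, and with $\|R_t\|\le\omega^2/100$. Since $\|g_{t+1}g_t\|\ge\omega$, we have $|v_{t+1}^*u_t|\ge\omega-\omega/50$.

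Suppose that $w\ne0$ and $|v_t^*w|\ge\frac\omega2\|w\|$. Then $\|g_tw\|\ge\frac\omega2\|w\|$, and $g_tw$ is a multiple of a vector at distance at most $\omega/50$ from $u_t$. Therefore $|v_{t+1}^*g_tw|\ge\frac\omega2\|g_tw\|$. Starting from $w=v_0$ we obtain by induction
\[
a_{m_jN}(x_j)\ge\sum_{t<m_j}a_N(x_{j+tN})+m_j\log\frac\omega2.
\]
Now average over $j$ and use \eqref{eq: blocks}.
\end{proof}

\subsection{Cutoff functions}
Given $Z\subset M$ and $0<\rho<1$, there is a smooth function $\psi$ with values in $[0,1]$ that equals $1$ on $Z$, vanishes at all points whose distance to $Z$ is at least $\rho$, and satisfies
\begin{equation}\label{eq: cutoff}
\|\psi\|_r\le C_r\rho^{-r}\quad\text{for all }r>0.
\end{equation}
In case (S) take the indicator function of the open $\rho$-neighborhood of $Z$. In case (H) mollify that of the $\rho/2$-neighborhood. We call $\psi$ a \emph{cutoff for $Z$ at scale $\rho$}.

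\subsection{Polynomial inequalities}
By Chebyshev's inequality, a complex polynomial $P(t)=at^m+\cdots$ of degree $m$ satisfies
\begin{equation}\label{eq: cheb}
\max_{t\in[-\rho,\rho]}|P(t)|\ge|a|(\rho/2)^m.
\end{equation}
We also need the Remez-type inequality of Brudnyi and Ganzburg \cite{BrG}. If $\Omega\subset\R^u$ is a convex body and $P\neq0$ is a polynomial of degree at most $m$, then
\begin{equation}\label{eq: remez}
\operatorname{vol}\big\{\zeta\in\Omega:|P(\zeta)|\le t\sup\nolimits_\Omega|P|\big\}\le4u\,t^{1/m}\operatorname{vol}\Omega .
\end{equation}
Complex coefficients are allowed, as one sees by taking the real part of a suitable unimodular multiple of $P$. Integrating \eqref{eq: remez} gives
\begin{equation}\label{eq: logmean}
\frac1{\operatorname{vol}\Omega}\int_\Omega\log|P|\ge\log\sup\nolimits_\Omega|P|-C_{u,m}.
\end{equation}

The following lemma converts singular values into eigenvalues. It plays the role that the theorem of Abels, Margulis and Soifer \cite{AMS} plays for semigroups.

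\begin{lemma}\label{lem: twist}
Let $u\in\{1,2\}$, let $g_1,\dots,g_u\in\GL(d,\CC)$ and let $0<\rho\le1/2$. There are real matrices $E_i$ with $\|E_i\|\le\rho$ such that $g=g_u(I+E_u)\cdots g_1(I+E_1)$ satisfies
\[
C^{-1}\rho^{2d}\prod_i\|\Lambda^qg_i\|\le\spr(\Lambda^qg)\le C\prod_i\|\Lambda^qg_i\|\quad\text{for }1\le q\le d,
\]
where $C$ depends only on $d$.
\end{lemma}

\begin{proof}
The upper bound is clear. The polynomial $P_q(E_1,\dots,E_u)=\tr\Lambda^qg$ has degree at most $2d$. It is a linear combination of the products formed with one $q\times q$ minor of each $I+E_i$, and these products are linearly independent polynomials. The coefficients are all the products formed with one entry of each $\Lambda^qg_i$. By equivalence of norms and rescaling, the supremum of $|P_q|$ over $\{\max_i\|E_i\|\le\rho\}$ is at least $C^{-1}\rho^{2d}\prod_i\|\Lambda^qg_i\|$.

By \eqref{eq: remez}, there is a point of this set at which every $|P_q|$ is at least $C^{-1}$ times its supremum. Finally, $|P_q|\le2^d\spr(\Lambda^qg)$.
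\end{proof}

\section{Proofs of the main results}\label{sec: proofs}

\subsection{Proof of Theorems \ref{thm: complex} and \ref{thm: equi}}
In this subsection $a_n=\log\|\Lambda^kA^n\|$. We first show that lack of domination causes a loss of volume growth on periodic orbits.

\begin{proposition}\label{prop: loss}
Suppose that $A$ has a $k$-gap and no dominated splitting of index $k$. Then there are $\gamma>0$, $\nu\in\cM(f)$ and periodic points $p^j$ such that
\[
\mu_{p^j}\to\nu\quad\text{and}\quad L_k(A,p^j)\le L_k(A,\nu)-\gamma\ \text{ for all }j.
\]
\end{proposition}

\begin{proof}
Take $x^j$ and $n_j$ as in \eqref{eq: nondom}, and an integer $R>K/\theta$. Apply \eqref{eq: closing} with $s=Rn_j$ to get $p^j\in\Fix(f^{m_j})$, where $n_j/m_j\to\tau:=1/(2R+1)$. By Lemma \ref{lem: nearby}, \eqref{eq: nondom} still holds with $p^j$ in place of $x^j$.

Along a subsequence, the empirical measures of $p^j$ over the time intervals $[0,n_j)$ and $[n_j,m_j)$ converge to invariant measures $\nu'$ and $\nu''$. Thus $\mu_{p^j}\to\nu:=\tau\nu'+(1-\tau)\nu''$. Because $A$ has a $k$-gap, $\Delta:=\lambda_k(A,\nu')-\lambda_{k+1}(A,\nu')$ is positive.

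Every invertible matrix $g$ satisfies
\[
2\log\|\Lambda^kg\|=\log\|\Lambda^{k-1}g\|+\log\|\Lambda^{k+1}g\|+\log\frac{\sigma_k(g)}{\sigma_{k+1}(g)}.
\]
Hence Lemma \ref{lem: usc}, used for $q=k\pm1$, gives
\[
\limsup_j\frac{a_{n_j}(p^j)}{n_j}\le\frac{L_{k-1}(A,\nu')+L_{k+1}(A,\nu')}2=L_k(A,\nu')-\frac\Delta2.
\]
We also have $m_jL_k(A,p^j)\le a_{n_j}(p^j)+a_{m_j-n_j}(f^{n_j}(p^j))$. Applying Lemma \ref{lem: usc} to the last term, we get $\limsup_jL_k(A,p^j)\le L_k(A,\nu)-\tau\Delta/2$. Take $\gamma=\tau\Delta/4$ and discard finitely many $j$.
\end{proof}

The next proposition is the heart of the paper. It says that a smooth perturbation can make up for any such loss.

\begin{proposition}\label{prop: recover}
Suppose that $A$ has a $k$-gap, and let $\nu\in\cM(f)$ and $r,\eps>0$. There is a neighborhood $\cV$ of $\nu$ such that for every periodic point $p$ with $\mu_p\in\cV$ there is a smooth real $W$ with
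\[
\|W\|_r<\eps\quad\text{and}\quad L_k(A_W,p)\ge L_k(A,\nu)-\eps.
\]
\end{proposition}

\begin{proof}
We may assume that $r$ is an integer. Fix $0<\eta<1/3$. In this proof the constants $C$ depend only on $A$, $f$ and $r$. It suffices to obtain the lower bound $L_k(A,\nu)-C\eta$.

\smallskip
\emph{Step 1: a function that detects loss of growth.}
By Kingman's theorem and the $k$-gap, the invariant function
\[
g(x)=\lim_{n\to\infty}\frac1n\log\frac{\sigma_k(A^n(x))}{\sigma_{k+1}(A^n(x))}
\]
is defined and positive $\nu$-almost everywhere. Choose $c>0$ such that $Y=\{g<c\}$ has measure less than $\eta$, and put $\delta=\min\{\eta,c/7\}$. Choose a Lipschitz function $\chi\colon M\to[0,1]$ with $\int|\chi-1_Y|\,d\nu<\delta^3/2$. For a large integer $N$ define the continuous function
\[
D(x)=\max\Big\{a_N(x)+a_N(x_N)-a_{2N}(x),\ \ cN-\log\frac{\sigma_k(A^N(x))}{\sigma_{k+1}(A^N(x))},\ \ \sum_{i<N}\chi(x_i)\Big\}.
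\]
Put $b_1=6b+3d$ and $K_1=2K+2\kappa$. If $N$ is large, then the definition of $b$ and Lemma \ref{lem: nearby} give
\begin{equation}\label{eq: slow}
|D(x)-D(y)|\le b_1\quad\text{whenever }y=f(x)\text{ or }\dist(x,y)\le e^{-K_1N}.
\end{equation}

Since $Y$ is invariant, Markov's inequality shows that $|\frac1N\sum_{i<N}\chi(x_i)-1_Y(x)|<\delta$ outside a set of measure at most $\delta^2/2$. The first two terms in $D$, divided by $N$, converge in measure to $0$ and to $c-g$. So for large $N$, outside a set of measure less than $\delta^2$, we have $D>2\delta N$ on $Y$ and $D<\delta N$ off $Y$. Therefore $\mu=\nu$ satisfies
\begin{equation}\label{eq: nbhd}
\begin{gathered}
\mu\{\delta N\le D\le2\delta N\}<\delta^2,\qquad\mu\{D\ge\delta N\}<2\eta,\\
\frac1N\int a_N\,d\mu>L_k(A,\nu)-\eta.
\end{gathered}
\end{equation}
The two sets are closed, so \eqref{eq: nbhd} defines a neighborhood $\cV$ of $\nu$. The further requirements below that $N$ be large do not depend on the periodic orbit. Let $p$ have period $n$ and $\mu_p\in\cV$. We index its orbit by $\Z/n\Z$.

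\smallskip
\emph{Step 2: a level that is rarely crossed.}
For large $N$, the interval $[\delta N,2\delta N]$ contains at least $\delta N/(5b_1)$ disjoint closed intervals of length $4b_1$. By \eqref{eq: nbhd} one of them, say $[s-2b_1,s+2b_1]$, contains $D(p_i)$ for at most $5b_1\delta n/N$ indices $i$.

Let $\psi$ be a cutoff for $\{p_i:|D(p_i)-s|\le b_1\}$ at scale $e^{-K_1N}$. By \eqref{eq: slow}, $\psi(p_i)>0$ implies $|D(p_i)-s|\le2b_1$.

We modify $\psi$ so that its positive values on the orbit are not too small. Let $h(u)=e^{-1/\sqrt u}$ for $u>0$ and $h(u)=0$ for $u\le0$. For $\tau\in(0,1)$ put
\[
\varphi=h\circ(\psi-\tau)\quad\text{and}\quad S=\{i:\varphi(p_i)>0\}.
\]
Since $\int_0^1u^{-1/2}du=2$, the integral over $\tau$ of $-\sum_{i\in S}\log\varphi(p_i)$ is at most twice the number of indices with $\psi(p_i)>0$. We can thus fix $\tau$ so that
\begin{equation}\label{eq: sparse}
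|S|\le\frac{C\delta n}N,\qquad\sum_{i\in S}\log\varphi(p_i)\ge-\frac{C\delta n}N,\qquad\|\varphi\|_r\le Ce^{r^2K_1N}.
\end{equation}
The last bound comes from \eqref{eq: cutoff} and the chain rule. Note that $S$ contains every $i$ with $|D(p_i)-s|\le b_1$. By \eqref{eq: slow}, the sign of $D(p_i)-s$ is therefore constant on each arc of $\Z/n\Z$ that avoids $S$.

\smallskip
\emph{Step 3: growth between the crossings.}
For an interval of times $J=[i,i')$ write $G_J=\Lambda^kA^{i'-i}(p_i)$. Call $J$ \emph{good} if $D(p_j)\le2\delta N$ for all $j\in J$. On a good interval Lemma \ref{lem: avalanche} applies with $\omega=e^{-2\delta N}$, because $e^{(2\delta-c)N}\le e^{-5\delta N}\le\omega^2/100$ for large $N$. It gives
\begin{equation}\label{eq: good}
\log\|G_J\|\ge\frac1N\sum_{j\in J}a_N(p_j)-3\delta|J|-2bN.
\end{equation}

Suppose that $S$ is empty. Then $D-s$ has constant sign on the orbit, and this sign is negative by \eqref{eq: nbhd}. So \eqref{eq: good} holds for arbitrarily long intervals. It follows that $L_k(A,p)\ge L_k(A,\nu)-4\eta$, and we take $W=0$.

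Otherwise we may assume that $0\in S$. Cut $[0,n)$ at the elements of $S$ into $|S|$ intervals $J=[i,i')$. By Step 2, each of them is good or has $D(p_j)\ge\delta N$ for all $j\in J$. Those of the second kind have total length at most $2\eta n$, and they satisfy
\[
\log\|G_J\|\ge-b|J|\ge\frac1N\sum_{j\in J}a_N(p_j)-2b|J|.
\]
Adding up and using \eqref{eq: nbhd} and \eqref{eq: sparse}, we obtain
\begin{equation}\label{eq: pieces}
\begin{split}
\sum_J\log\|G_J\|&\ge\frac nN\int a_N\,d\mu_p-3\delta n-2bN|S|-4b\eta n\\
&\ge n\big(L_k(A,\nu)-C\eta\big).
\end{split}
\end{equation}

\smallskip
\emph{Step 4: the perturbation.}
Let $Q=UV$, where $U$ and $V$ are real matrices of sizes $d\times k$ and $k\times d$ with entries in $[-1,1]$. The matrix $\Lambda^kQ$ has rank at most one. Its entries are the products of a maximal minor of $U$ and a maximal minor of $V$, so they are linearly independent polynomials in $(U,V)$. By \eqref{eq: logmean}, for every $G\ne0$ the mean over $(U,V)$ of $\log|\tr(G\,\Lambda^kQ)|$ is at least $\log\|G\|-C$. Hence we can fix $Q$ with
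\begin{equation}\label{eq: Q}
\sum_J\log|\tr(G_J\,\Lambda^kQ)|\ge\sum_J\log\|G_J\|-C|S|.
\end{equation}

Consider the polynomial $P(t)=\tr\Lambda^kA_{t\varphi Q}^n(p)$. Only the factors indexed by $S$ depend on $t$. Each of them has degree at most $k$, and its coefficient of $t^k$ is $\varphi(p_i)^k\,\Lambda^kA(p_i)\,\Lambda^kQ$. Since $\Lambda^kQ$ has rank one, $P$ has degree $k|S|$ and leading coefficient
\[
\prod_{i\in S}\varphi(p_i)^k\cdot\prod_J\tr(G_J\,\Lambda^kQ).
\]
Let $\rho=e^{-(r^2K_1+1)N}$. By \eqref{eq: cheb}, \eqref{eq: sparse}, \eqref{eq: pieces} and \eqref{eq: Q}, there is $t\in[-\rho,\rho]$ such that
\[
\log\big(2^{-d}|P(t)|\big)\ge n\big(L_k(A,\nu)-C\eta\big)-CN|S|\ge n\big(L_k(A,\nu)-C\eta\big).
\]
Put $W=t\varphi Q$. The left-hand side is at most $nL_k(A_W,p)$. Moreover $\|W\|_r\le Ce^{-N}$, which is less than $\eps$ for large $N$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: complex}]
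Suppose that the conclusion fails for some $r$ and $\eps<1$. Take $\gamma$, $\nu$ and $p^j$ from Proposition \ref{prop: loss}. By Lemma \ref{lem: usc}, after decreasing $\eps$ we have
\[
L_k(A_W,p^j)\le L_k(A,\nu)+\gamma/7
\]
for all large $j$ and all $W$ with $\|W\|_r<\eps$. By Proposition \ref{prop: recover}, for $p=p^j$ with $j$ large there is a smooth $W$ with $\|W\|_r<\eps/2$ and $L_k(A_W,p)\ge L_k(A,\nu)-\gamma/7$. On the complex disc $|z|<2$ define
\[
u(z)=L_k(A,\nu)+\gamma/7-L_k(A_{zW},p).
\]
Then $u\ge0$, $u(0)\ge\gamma$ and $u(1)\le2\gamma/7$.

Let $n$ be the period of $p$. By assumption $\lambda_k(A_{zW},p)>\lambda_{k+1}(A_{zW},p)$ throughout the disc. So $\Lambda^kA_{zW}^n(p)$ has exactly one eigenvalue of maximal modulus, and it is simple. This eigenvalue is a nonvanishing holomorphic function of $z$, and hence $u$ is harmonic. Harnack's inequality gives $u(0)\le3u(1)\le6\gamma/7$, a contradiction.
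\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: equi}]
Suppose that $A$ has a dominated splitting of index $k$. Then it has a $k$-gap. For $B$ close to $A$ in $C^0$, the number $L_k(B,p)$ is the $\mu_p$-average of $\log\|\Lambda^kB(x)|_{\Lambda^k\cE_B(x)}\|$, where $\cE_B$ is the dominating bundle of $B$. This function depends continuously on $B$ in the uniform norm, which gives equicontinuity.

Conversely, suppose that $A$ has a $k$-gap and no such splitting, and take $\gamma$ and $p^j$ from Proposition \ref{prop: loss}. For any $r$ and $\eps$, Proposition \ref{prop: recover} gives $j$ and a smooth real $W$ with $\|W\|_r<\eps$ and $L_k(A_W,p^j)-L_k(A,p^j)\ge\gamma/2$. So equicontinuity fails.
\end{proof}

\subsection{Proof of Theorem \ref{thm: holder}}
We shall copy the matrices of an orbit segment onto a nearby periodic orbit. As in Contreras' work on ergodic optimization \cite{Con}, the H\"older cost of a perturbation along a periodic orbit is governed by the distances between its points. We need to close the segment without shrinking any of these distances by much.

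\begin{lemma}\label{lem: separated}
Let $f$ be of type \textup{(S)} or Anosov. There is $K_2>0$ with the following property. For every $\eta>0$ there are $C$ and $n_0$ such that, for all $x\in M$ and $n\ge n_0$, some $p\in\Fix(f^m)$ with $n<m\le(1+K_2\eta)n$ satisfies
\begin{itemize}
\item[(a)] $\dist(p_i,x_i)\le Ce^{-\eta n}$ for $0\le i\le n$;
\item[(b)] $\dist(x_i,x_j)\le n^C\dist(p_i,p_j)$ for $0\le i<j\le n$;
\item[(c)] $\dist(p_i,p_n)\ge e^{-2\eta n}$ for $0\le i<n$.
\end{itemize}
\end{lemma}

\begin{proof}
\emph{Type \textup{(S)}.} Let $s=\lceil\eta n\rceil$. Choose $h\le C\log n$ such that every symbol has more than $n$ admissible continuations of length $h$, both to the right and to the left. Put $p[t]=x[t]$ for $-s\le t\le n+s$.

For each $1\le u\le n$, at most one continuation to the right satisfies $p[t]=p[t-u]$ for all $t\in(n+s,n+s+h]$. Choose a continuation for which this fails for every such $u$. Extend to the left in the symmetric way, and close up the resulting word by adding boundedly many symbols.

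Property (a) is clear, and $\dist(p_i,p_n)\ge e^{-s-h}$ gives (c). For (b), let $\dist(x_i,x_j)=e^{-|t|}$ with $x[i+t]\ne x[j+t]$. If both $i+t$ and $j+t$ lie in $[-s,n+s]$, then $\dist(p_i,p_j)\ge e^{-|t|}$. Otherwise $j+t>n+s$ or $i+t<-s$, and the choice of the continuations, with $u=j-i$, gives $\dist(p_i,p_j)\ge e^{-|t|-h}$.

\smallskip
\emph{The Anosov case.} We work with a smooth adapted metric, so that $\|Df^{-1}|_{E^u}\|\le\lambda<1$. This changes distances by a bounded factor, which the estimates below absorb. Put $F_i=\exp_{x_{i+1}}^{-1}\circ f\circ\exp_{x_i}$, and near the origin of $\bigoplus_{i=0}^nT_{x_i}M$ define
\[
\Phi(\xi_0,\dots,\xi_n)=\big((\xi_{i+1}-F_i(\xi_i))_{0\le i<n},\ \pi^s\xi_0,\ \pi^u\xi_n\big),
\]
where $\pi^s,\pi^u$ are the projections of the hyperbolic splitting.

In the maximum norms, the derivatives of $\Phi$ of each order are bounded independently of $x$ and $n$. So is $D\Phi(0)^{-1}$, as one sees by solving for the stable components forwards and for the unstable components backwards. By the inverse function theorem, $\Phi$ is invertible on a ball of uniform radius, its image contains a ball of uniform radius, and the derivatives of $\Phi^{-1}$ of each order are uniformly bounded. For small $\zeta\in E^s(x_0)\oplus E^u(x_n)$, the vector $\Phi^{-1}(0,\zeta)$ represents an orbit segment $y_0(\zeta),\dots,y_n(\zeta)$. Every orbit segment close enough to $x_0,\dots,x_n$ is of this form.

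Let $\rho=e^{-\eta n}$ and let $\Omega$ be the ball $|\zeta|\le\rho$. Embed $M$ in a Euclidean space, and for $0\le i<j\le n$ put
\[
H_{ij}(\zeta)=|y_i(\zeta)-y_j(\zeta)|^2,\qquad m_{ij}=\sup\nolimits_\Omega H_{ij}.
\]
We first bound $m_{ij}$ from below. If $\zeta=(0,w)$ with $|w|=\rho$, then $\exp_{x_i}^{-1}y_i(\zeta)=Df^{i-n}w+O(\rho^2)$. So for $i<n$,
\[
\dist(y_i,y_n)+\dist(x_i,x_n)\ge\dist(y_n,x_n)-\dist(y_i,x_i)\ge(1-\lambda)\rho-C\rho^2.
\]
Thus $m_{in}\ge C^{-1}\rho^2$. Since $f^{n-j}$ is $e^{\kappa n}$-Lipschitz, $m_{ij}\ge C^{-1}e^{-2\kappa n}\rho^2$ for all $i<j$.

Fix an integer $R$ with $(R-3)\eta>2\kappa$, and let $P_{ij}$ be the Taylor polynomial of $H_{ij}$ at $0$ of degree $R-1$. On $2\Omega$ we have $|H_{ij}-P_{ij}|\le C\rho^R\le C\rho\,m_{ij}$. For large $n$ this gives $m_{ij}/2\le\sup_\Omega|P_{ij}|\le2m_{ij}$. By rescaling and equivalence of norms, $|\nabla P_{ij}|\le Cm_{ij}/\rho$ on $2\Omega$.

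Apply \eqref{eq: remez} with $t=n^{-3R}$. Each of the at most $n^2$ pairs $i<j$ excludes a proportion at most $Cn^{-3}$ of $\Omega$. So there is $\zeta_*\in\Omega$ with $|P_{ij}(\zeta_*)|\ge n^{-3R}m_{ij}/2$ for all pairs.

Now apply \eqref{eq: closing} to $y_0(\zeta_*)$ with $s=\lceil2\eta n/\theta\rceil$. The resulting periodic point satisfies $p_i=y_i(\zeta)$ for $0\le i\le n$, where $|\zeta-\zeta_*|\le C\rho^2$. This gives (a), and also
\[
H_{ij}(\zeta)\ge\big(n^{-3R}/2-C\rho\big)m_{ij}\ge n^{-3R}m_{ij}/4.
\]
Property (b) follows because $m_{ij}\ge H_{ij}(0)$, and (c) follows because $m_{in}\ge C^{-1}\rho^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: holder}]
Fix $0<\eta<1/K_2$ and take $p$ and $m$ from Lemma \ref{lem: separated}. All estimates below are uniform in $x$. By (c), the points $p_0,\dots,p_n$ are distinct. For $n<j<m$ we have $\dist(p_n,p_j)\ge e^{-\kappa(j-n)}\dist(p_{2n-j},p_n)$. Hence, with $K_3=2+\kappa K_2$,
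\begin{equation}\label{eq: marker}
\dist(p_n,p_j)\ge e^{-K_3\eta n}\quad\text{for }0\le j<m,\ j\ne n.
\end{equation}

For $0\le i<n$ put $W_1(p_i)=A(p_i)^{-1}A(x_i)-I$. By (a) and (b),
\[
\|W_1(p_i)\|\le Ce^{-\beta\eta n}\quad\text{and}\quad\|W_1(p_i)-W_1(p_j)\|\le n^C\dist(p_i,p_j)^\beta.
\]
Interpolating, we get $\|W_1(p_i)-W_1(p_j)\|\le n^Ce^{-(\beta-\alpha)\eta n}\dist(p_i,p_j)^\alpha$. The function $\dist^\alpha$ is a metric. So McShane's extension, applied to each real coordinate and followed by truncation, extends $W_1$ to $M$ with $\|W_1\|_\alpha\to0$ as $n\to\infty$. By construction,
\[
g:=A_{W_1}^m(p_n)=A^n(x)\,A_{W_1}^{m-n}(p_n).
\]
The last factor and its inverse have norm at most $e^{(b+1)K_2\eta n}$.

Apply Lemma \ref{lem: twist} to $g$, with $u=1$ and $\rho=e^{-(\alpha K_3+1)\eta n}$, to get a matrix $E$. Let $\psi$ be a cutoff for $\{p_n\}$ at scale $e^{-K_3\eta n}$, and put
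\[
W=W_1+\psi\cdot(I+W_1(p_n))E.
\]
Then $\|W\|_\alpha\to0$ as $n\to\infty$ by \eqref{eq: cutoff}, and $A_W^m(p_n)=g(I+E)$ by \eqref{eq: marker}. Thus for large $n$ and all $q$,
\[
\big|mL_q(A_W,p)-\log\|\Lambda^qA^n(x)\|\big|\le K_4\eta n,
\]
with $K_4$ independent of $\eta$. Since $n<m\le(1+K_2\eta)n$, the required inequalities hold if $\eta$ is small.

These inequalities are $C^0$-open in $W$, and $W$ is a uniform limit of smooth maps whose $\alpha$-H\"older norms are at most $C\|W\|_\alpha$. So $W$ can be taken smooth. The last assertion of the theorem follows from \eqref{eq: nondom}.
\end{proof}

\subsection{Proof of Theorem \ref{thm: star}}
Uniform hyperbolicity is $C^0$-open, so it implies the star property. Conversely, let $A$ be $C^r$-star. We have $e^tA_W=A_{W'}$ with $W'=e^t(I+W)-I$, and multiplication by $e^t$ adds $t$ to every exponent. Hence there are $c,\eps>0$ such that
\begin{equation}\label{eq: away}
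|\lambda_q(A_W,p)|\ge c\quad\text{for all $q$, all $p\in\Per(f)$ and all smooth $W$ with }\|W\|_r<\eps.
\end{equation}

\begin{lemma}\label{lem: index}
The number of positive exponents of $A$ is the same at all periodic points.
\end{lemma}

\begin{proof}
Otherwise there are $k$ and periodic points $p,p'$, with orbits $O,O'$, such that $\lambda_k(A,p)>0>\lambda_k(A,p')$. Choose $a\in(0,1)$ with $a\lambda_k(A,p)+(1-a)\lambda_k(A,p')=0$. Take heteroclinic points $y\in W^u(O')\cap W^s(O)$ and $y'\in W^u(O)\cap W^s(O')$.

Shadowing this cycle, with errors that tend to zero, we find periodic points $z^n\to y$ of period $u_n+v_n$ such that $f^{u_n}(z^n)\to y'$, $u_n/n\to a$ and $v_n/n\to1-a$. Apart from boundedly many at each end, the first $u_n$ iterates lie in any given neighborhood of $O$, and the next $v_n$ lie in any given neighborhood of $O'$. The points $y$ and $y'$ are isolated in the cycle. So there are fixed disjoint balls around them that the orbit of $z^n$ visits exactly once per period, for large $n$.

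We claim that for every $q$,
\begin{equation}\label{eq: segment}
\frac1{u_n}\log\|\Lambda^qA^{u_n}(z^n)\|\longrightarrow L_q(A,p).
\end{equation}
The upper bound is Lemma \ref{lem: usc}, and the cases $q=0$ and $q=d$ are clear. Suppose that $\lambda_q(A,p)>\lambda_{q+1}(A,p)$. For small $\delta$ and large $N$, the hypotheses of Lemma \ref{lem: avalanche} hold on a neighborhood of $O$ with $\omega=e^{-\delta N}$. So the lower limit is at least $L_q(A,p)-2\delta$, and \eqref{eq: segment} holds for this $q$. Between consecutive indices treated so far, $q\mapsto L_q(A,p)$ is affine, while $q\mapsto\log\|\Lambda^qg\|$ is concave for every $g$. This proves the claim. The same argument applies to the remaining $v_n$ iterates and $p'$.

Apply Lemma \ref{lem: twist} to $g_1=A^{u_n}(z^n)$ and $g_2=A^{v_n}(f^{u_n}(z^n))$, with a small $\rho$ independent of $n$. Using cutoffs at a fixed scale, we get smooth maps $W_n$ with $\|W_n\|_r<\eps$ that equal $E_1$ at $z^n$, equal $E_2$ at $f^{u_n}(z^n)$, and vanish on the rest of the orbit. Then $L_q(A_{W_n},z^n)\to aL_q(A,p)+(1-a)L_q(A,p')$ for every $q$. In particular $\lambda_k(A_{W_n},z^n)\to0$, which contradicts \eqref{eq: away}.
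\end{proof}

\begin{proof}[End of the proof of Theorem \ref{thm: star}]
Let $k$ be the number given by Lemma \ref{lem: index}. By \eqref{eq: away} and continuity along the path $t\mapsto tW$, each $A_W$ in \eqref{eq: away} also has exactly $k$ positive exponents at every periodic point. By Theorem \ref{thm: kalinin}, for every ergodic measure the cocycle $A$ has $k$ exponents that are at least $c$ and $d-k$ exponents that are at most $-c$.

If $0<k<d$, then $A$ has a dominated splitting $\cE\oplus\cF$ of index $k$. This follows from Theorem \ref{thm: complex} in case (1) and from Theorem \ref{thm: holder} in case (2). If $k=0$ or $k=d$, we use the trivial splitting with $\dim\cE=k$.

For every invariant measure, all exponents of $A|_\cF$ are at most $-c$. The argument of Lemma \ref{lem: usc}, applied to $A|_\cF$, gives
\[
\limsup_{n\to\infty}\frac1n\sup_{x\in M}\log\|A^n(x)|_{\cF(x)}\|\le-c.
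\]
The same holds for the inverse of $A|_\cE$ over $f^{-1}$. Thus $A$ is uniformly hyperbolic.
\end{proof}

\section{Applications}\label{sec: applications}
We now show that the uniform invariants of a generic cocycle can be read from its periodic data. Let $\cX$ be one of the following Baire spaces.
\begin{enumerate}
\item The complex cocycles of class $C^r$, where $0<r\le\infty$, with the $C^r$ topology.
\item The real cocycles that are $\|\cdot\|_\alpha$-limits of smooth ones (the little H\"older space), with the $C^\alpha$ topology. Here either $f$ is of type (S) and $\alpha>0$, or $f$ is Anosov and $0<\alpha<1$.
\end{enumerate}
In case (H), the elements of $\cX$ are maps on the ambient manifold that are invertible on $M$.

\begin{corollary}\label{cor: generic}
For every $A$ in a residual subset of $\cX$ and every $k$, the cocycle $A$ has a dominated splitting of index $k$ if and only if it has a uniform periodic $k$-gap.
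\end{corollary}

\begin{proof}
Given $k$ and $j\ge1$, consider the set of $A\in\cX$ that have either a dominated splitting of index $k$ or a periodic point with $\lambda_k-\lambda_{k+1}<1/j$. This set is open. In case (1), a cocycle outside it has a $k$-gap and no dominated splitting of index $k$, so the set is dense by Theorem \ref{thm: complex}. In case (2), density follows by applying Theorem \ref{thm: holder} to smooth cocycles. Now intersect over $k$ and $j$.
\end{proof}

The \emph{Sacker--Sell spectrum} $\Sigma(A)$ is the closed set of those $t\in\R$ for which $e^{-t}A$ is not uniformly hyperbolic. It contains all periodic exponents. The boundary points of $\Sigma(A)$ are limits of periodic exponents, by \cite{JPS} and Theorem \ref{thm: kalinin}. The example in \cite{Vel} shows that interior points need not be.

\begin{corollary}\label{cor: spectrum}
For every $A$ in a residual subset of $\cX$,
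\[
\Sigma(A)=\overline{\{\lambda_q(A,p):\ p\in\Per(f),\ 1\le q\le d\}}.
\]
\end{corollary}

\begin{proof}
Let $J'\subset J$ be intervals with rational endpoints, with $J'$ compact and $J$ open. Consider the set of $A\in\cX$ such that either $\Sigma(A)\cap J'=\emptyset$ or some periodic exponent of $A$ lies in $J$. This set is open.

To see that it is dense, let $A\in\cX$, which we take smooth in case (2), and suppose that $t\in\Sigma(A)\cap J'$. By Theorem \ref{thm: star} applied to $e^{-t}A$, there are cocycles arbitrarily close to $A$ for which $t$ is a periodic exponent. The intersection over all pairs $J'\subset J$ is the required residual set.
\end{proof}

\end{document}
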